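\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Stab}{\operatorname{Stab}}
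\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title[The Akemann--Ostrand property without bi-exactness]{A group with the Akemann--Ostrand property which is not bi-exact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated exact group which has the Akemann--Ostrand property but is not bi-exact. Its von Neumann algebra is a strongly solid II$_1$ factor. Thus neither the hypothesis nor the conclusion of Ozawa's solidity theorem characterizes bi-exact groups. The group is a double of a free group over a malnormal subgroup, and we determine which of these doubles have the Akemann--Ostrand property. We also prove a relative strong solidity result for their crossed products.
\end{abstract}

\maketitle

\section{Introduction}

A countable group $G$ acts on $\ell^2(G)$ by left and right translations $\lambda$ and $\rho$. The resulting representation of $G\times G$ is weakly contained in the regular one only when $G$ is amenable. Akemann and Ostrand \cite{AO75} discovered that for free groups this obstruction disappears modulo compact operators. Accordingly, $G$ has the \emph{Akemann--Ostrand property}, or (AO), if the multiplication map
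\begin{equation}\label{AO}
C^*_\lambda(G)\otimes_{\mathrm{alg}}C^*_\rho(G)\longrightarrow B(\ell^2(G))/K(\ell^2(G))
\end{equation}
is continuous for the minimal tensor norm. This holds for lattices in rank one Lie groups \cite{Sk88} and for hyperbolic groups \cite{HG04}. Ozawa \cite{Oz04} proved that if $G$ is exact and has (AO), then $LG$ is \emph{solid}: the relative commutant of any diffuse subalgebra is amenable.

The usual way to obtain (AO) is through a geometric condition, isolated in \cite{Oz06} (see \cite[Chapter 15]{BO08}). The group $G$ is \emph{bi-exact} if it is exact and there is a map $\mu:G\to\Prob(G)$ such that
\begin{equation}\label{S}
\lim_{x\to\infty}\|\mu(sxt^{-1})-s\mu(x)\|_1=0\quad\text{for all }s,t\in G.
\end{equation}
So for exact groups we have
\[\text{$G$ is bi-exact}\ \Longrightarrow\ \text{$G$ has (AO)}\ \Longrightarrow\ \text{$LG$ is solid}.\]
It is natural to ask whether these conditions imply bi-exactness in return. We refer to \cite{AD09} for a comparison of the first two.

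Bi-exactness has since been studied extensively. Sako \cite{Sa09} showed that it is invariant under measure equivalence. Ding and Peterson \cite{DP23} extended it to von Neumann algebras and showed that $G$ is bi-exact if and only if $LG$ is. They also found solid factors that are not bi-exact, among crossed products and $q$-Gaussian algebras. Recent results for relatively hyperbolic groups appear in \cite{CTY26}. As far as we know, it has remained open whether an exact group with (AO) must be bi-exact, and even whether a group with a solid von Neumann algebra must be bi-exact.

In this article we answer both questions in the negative.

\begin{thma}
There exists a finitely generated, torsion-free, ICC, exact group which has the Akemann--Ostrand property and is not bi-exact.
\end{thma}

Bi-exactness says that a certain action at infinity is amenable, while (AO) says that the associated representation is tempered. Non-amenable actions with a tempered representation are familiar among homogeneous spaces \cite{BK15}. The difficulty is to make this happen at infinity in a group, and for all vectors at once.

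We use doubles of free groups. Say that an action $\Lambda\acts I$ on a countable set is \emph{tempered at infinity} if, for every $a\in\C\Lambda$, the essential norm of $a$ on $\ell^2(I)$ is at most its norm on $\ell^2(\Lambda)$. Thus (AO) means that the left-right action $G\times G\acts G$ is tempered at infinity. Recall that $C<F$ is \emph{malnormal} if $C\cap fCf^{-1}=\{e\}$ for all $f\in F\setminus C$.

\begin{thmb}
Let $F$ be a free group of finite rank, let $C<F$ be a malnormal subgroup and put $G:=F*_CF$.
\begin{enumerate}
\item $G$ has (AO) if and only if $F\acts F/C$ is tempered at infinity.
\item If the Schreier graph of $F/C$ contains infinitely many disjoint finite subgraphs of average degree at least $3$, then $G$ is not bi-exact.
\end{enumerate}
\end{thmb}

The proof of (1) bears some resemblance to the argument which Boutonnet and Carderi \cite{BC17} used to prove maximal amenability results in hyperbolic group factors. They localize the Fourier coefficients of a central sequence by means of \emph{roaming} sets, that is, sets with infinitely many disjoint conjugates, and they obtain asymptotic orthogonality from sets whose two-sided translates are almost disjoint. We localize arbitrary sequences going to infinity. If the translates of a set are disjoint modulo smaller sets, then the sequences which it carries generate an induced representation. In a double, all but one of the resulting pieces are tempered for general reasons.

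To deduce Theorem A we build $C$ from randomly labelled graphs of large girth, as in the constructions of Gromov \cite{Gr03} and Osajda \cite{Os20}. Temperedness at infinity is then a norm estimate of the kind studied in \cite{BoC19}. We are free to delete a small proportion of the vertices, and this makes an elementary argument sufficient.

\begin{corc}
Let $G$ be as in Theorem A. Then $LG$ is a solid II$_1$ factor which is not bi-exact. Moreover the map \eqref{AO} extends to $C^*_\lambda(G)\otimes_{\min}C^*_\rho(G)$, but this extension has no unital completely positive lift to $B(\ell^2(G))$.
\end{corc}

Finally, one might hope to recognize bi-exactness from a stronger form of solidity, required of all crossed products. Popa and Vaes \cite{PV14b} proved such a property for weakly amenable bi-exact groups. Using the work of Ioana \cite{Io15} and Vaes \cite{Va14}, we show that our group has it as well. We write $\prec$ for Popa's intertwining relation \cite{Po06}.

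\begin{thmd}
Let $G=F*_CF$ be as in Theorem B. Consider a trace-preserving action of $G$ on an amenable tracial von Neumann algebra $(B,\tau)$ with separable predual, and put $M:=B\rtimes G$. For every projection $p\in M$ and every amenable subalgebra $A\subset pMp$, either $A\prec_MB$ or the normalizer of $A$ in $pMp$ generates an amenable algebra.
\end{thmd}

In particular, the factor in Corollary C is strongly solid in the sense of \cite{OP10}. We do not know whether a finitely presented group can satisfy Theorem A, or whether solidity of $LG$ implies (AO) for exact groups.

\subsection*{Organization of the article}

Section 2 contains the localization lemmas and some facts on labelled graphs. Theorem B is proved in Section 3. In Section 4 we construct the subgroup $C$ and deduce Theorem A and Corollary C. Section 5, which is independent of Section 4, contains the proof of Theorem D.

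\section{Preliminaries}

\subsection{Sequences going to infinity and roaming sets}

A unitary representation $\sigma$ of a countable group $\Lambda$ is \emph{tempered} if $\|\sigma(a)\|\leq\|\lambda(a)\|$ for all $a\in\C\Lambda$. This property passes to subrepresentations, ultrapowers, restrictions to subgroups and induced representations. The closed linear span of a family of tempered subrepresentations is tempered.

Let $\Lambda$ act on a countable set $I$, and let $\pi$ be the representation on $\ell^2(I)$. Fix a free ultrafilter $\omega$ and denote by $\cH$ the Hilbert space ultrapower of $\ell^2(I)$. For $W\subset I$, the projection $P_W$ onto $\ell^2(W)$ also acts on $\cH$.

By an \emph{ideal} we mean a $\Lambda$-invariant collection $\cI$ of subsets of $I$ which contains the finite sets and is stable under taking subsets and finite unions. The smallest ideal is denoted by $\Fin$. We put
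\[P_\cI:=\sup_{W\in\cI}P_W\in B(\cH),\qquad\cH(\cI):=P_\cI\cH.\]
The projection $P_\cI$ commutes with $\Lambda$ and with every $P_W$. A bounded sequence $(\xi_n)_n$ is orthogonal to $\cH(\cI)$ if and only if $\lim_\omega\|P_W\xi_n\|=0$ for all $W\in\cI$. In particular $\cH\ominus\cH(\Fin)$ consists of the sequences which tend weakly to $0$ along $\omega$. So the action is tempered at infinity if and only if $\cH\ominus\cH(\Fin)$ is tempered.

The next definition takes its name from the roaming sets of \cite{BC17}.

\begin{defn}
Let $\cI$ be an ideal and let $\Lambda_0<\Lambda$. A set $W\subset I$ is \emph{roaming off $\Lambda_0$ modulo $\cI$} if it is $\Lambda_0$-invariant and $\gamma W\cap W\in\cI$ for all $\gamma\in\Lambda\setminus\Lambda_0$.
\end{defn}

\begin{lem}\label{roaming}
Let $\cJ$ be the ideal generated by an ideal $\cI$ and by a family of sets $W$. Assume that each $W$ is roaming off some subgroup $\Lambda_W$ modulo $\cI$, and that $\Lambda_W\acts W$ is tempered at infinity. Then $\cH(\cJ)\ominus\cH(\cI)$ is tempered.
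\end{lem}
\begin{proof}
Fix one of the sets $W$ and let $K$ be the range of $P_W(1-P_\cI)$. Since $\Fin\subset\cI$, this is a tempered representation of $\Lambda_W$. The space $\gamma K$ is the range of $P_{\gamma W}(1-P_\cI)$. If $\gamma\Lambda_W\neq\gamma'\Lambda_W$, then
\[P_{\gamma W}P_{\gamma'W}=P_{\gamma W\cap\gamma'W}\leq P_\cI,\]
so $\gamma K\perp\gamma'K$. Hence the translates of $K$ span the representation induced from $K$, which is tempered. As $W$ varies, these representations span $\cH(\cJ)\ominus\cH(\cI)$.
\end{proof}

The part which escapes an ideal is handled by the usual argument for bi-exact groups.

\begin{lem}\label{marker}
Let $\cI$ be an ideal. Assume that there is a map $\nu:I\to\Prob(\Lambda)$ such that
\[\{x\in I:\|\nu(\gamma x)-\gamma\nu(x)\|_1>\varepsilon\}\in\cI\quad\text{for all }\gamma\in\Lambda,\ \varepsilon>0.\]
Then $\cH\ominus\cH(\cI)$ is tempered.
\end{lem}
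\begin{proof}
Define an isometry $V:\ell^2(I)\to\ell^2(I)\otimes\ell^2(\Lambda)$ by $V\delta_x=\delta_x\otimes\nu(x)^{1/2}$. For $\xi\in\ell^2(I)$ we have
\[\|(\pi\otimes\lambda)(\gamma)V\xi-V\pi(\gamma)\xi\|^2\leq\sum_x|\xi(x)|^2\,\|\gamma\nu(x)-\nu(\gamma x)\|_1.\]
So $V$ embeds $\cH\ominus\cH(\cI)$ equivariantly into the ultrapower of $\pi\otimes\lambda$. By Fell's absorption principle, $\pi\otimes\lambda$ is a multiple of $\lambda$.
\end{proof}

\begin{exmp}\label{exfree}
Let $G\times G$ act on $G$ by $(s,t)x=sxt^{-1}$. Given $\mu:G\to\Prob(G)$, let $\nu(x)$ be the image of $\mu(x)$ under $g\mapsto(g,x^{-1}g)$. Then
\[\|\nu(sxt^{-1})-(s,t)\nu(x)\|_1=\|\mu(sxt^{-1})-s\mu(x)\|_1.\]
For a free group $F$ of finite rank, the uniform measure $\mu(x)$ on the prefixes of $x$ satisfies \eqref{S}. So Lemma \ref{marker} applies to $F\times F\acts F$ with $\cI=\Fin$, and this action is tempered at infinity.
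\end{exmp}

\subsection{Free groups and labelled graphs}

Let $F$ be the free group on a finite set $S$, and let $\Sigma_k\subset F$ be the set of elements of length $k$. Haagerup's inequality \cite{Ha79} states that
\begin{equation}\label{haagerup}
\|\lambda(f)\|\leq(k+1)\|f\|_2\quad\text{for all }f\in\ell^2(\Sigma_k).
\end{equation}
We need its standard converse, compare \cite{Ha79,CHH88}.

\begin{lem}\label{RD}
Let $\sigma$ be a unitary representation of $F$ such that $\|\sigma(f)\|\leq9(k+1)^3\|f\|_2$ for all $k\geq0$ and $f\in\ell^2(\Sigma_k)$. Then $\sigma$ is tempered.
\end{lem}
\begin{proof}
If $a\in\C F$ is supported in the ball of radius $r$, then
\[\|\sigma(a)\|^{2n}=\|\sigma((a^*a)^n)\|\leq9(2nr+1)^4\|(a^*a)^n\|_2\leq9(2nr+1)^4\|\lambda(a)\|^{2n}.\]
Take $2n$-th roots and let $n\to\infty$.
\end{proof}

An \emph{$S$-graph} $\Theta$ is a graph whose edges are oriented and labelled by $S$, in such a way that each vertex has at most one incoming and at most one outgoing edge with any given label. An edge from $v$ to $w$ labelled $s$ is read as $sv=w$ and $s^{-1}w=v$, so words are read from right to left. A path is \emph{reduced} if it does not backtrack, or equivalently if its label is a reduced word.

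For $g\in F$, put $\pi_\Theta(g)\delta_v=\delta_{gv}$ if the reduced word $g$ labels a path starting at $v$, and $\pi_\Theta(g)\delta_v=0$ otherwise. We extend $\pi_\Theta$ linearly to $\C F$. Note that $\pi_\Theta(g)^*=\pi_\Theta(g^{-1})$, and that
\begin{equation}\label{submult}
\pi_\Theta(g)\pi_\Theta(h)\leq\pi_\Theta(gh)\quad\text{entrywise}.
\end{equation}
If $\Theta$ is a forest, each of its components embeds in the Cayley graph of $F$. Then $\pi_\Theta$ is a compression of a multiple of $\lambda$, so it satisfies \eqref{haagerup}.

\section{Doubles of free groups: proof of Theorem B}\label{doubles}

Write $G=F*_C\bar F$, where $f\mapsto\bar f$ is an isomorphism from $F$ onto the second copy and $\bar c=c$ for $c\in C$. Let $T$ be the Bass--Serre tree, with distance $d$. By malnormality, no non-trivial element of $G$ fixes two adjacent edges. An element fixing two edges fixes the segment joining them, so
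\begin{equation}\label{acyl}
\text{no non-trivial element of $G$ fixes two distinct edges of $T$.}
\end{equation}
In other words, $C$ is malnormal in $G$.

For $v=fC\in F/C$ put $x_v:=f\bar f^{-1}\in G$. This is well defined, and $v\mapsto x_v$ is injective because $F\cap\bar F=C$. We have
\begin{equation}\label{embed}
x_{sv}=s\,x_v\,\bar s^{-1}\quad\text{for all }s\in F.
\end{equation}

\subsection{The Akemann--Ostrand property}

By \eqref{embed}, $F/C$ is an invariant subset of $G$ for the subgroup $\{(s,\bar s):s\in F\}$ of $G\times G$. So if $G$ has (AO), then $F\acts F/C$ is tempered at infinity. In the rest of this subsection we assume that $F\acts F/C$ is tempered at infinity, and we prove the converse.

\begin{lem}\label{edge}
Put $\Delta(C):=\{(c,c):c\in C\}$. The action of $F\times F$ on $(F\times F)/\Delta(C)$ is tempered at infinity.
\end{lem}
\begin{proof}
Identify the coset space with $F\times F/C$, on which $(s,t)(x,v)=(sxt^{-1},sv)$. Let $\cJ$ be the ideal generated by $W:=\{e\}\times F/C$. It consists of the sets whose first projection is finite. Applying the map $\nu$ of Example \ref{exfree} to the first coordinate, Lemma \ref{marker} shows that $\cH\ominus\cH(\cJ)$ is tempered.

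The set $W$ is invariant under the diagonal copy of $F$ and is disjoint from its other translates. The action of the diagonal on $W$ is $F\acts F/C$. By Lemma \ref{roaming}, $\cH(\cJ)\ominus\cH(\Fin)$ is tempered.
\end{proof}

We now consider the action $G\times G\acts G$. For edges $\alpha,\alpha'$ and vertices $u,u'$ of $T$, and for $j\geq0$, put
\[W(\alpha,\alpha'):=\{x\in G:x\alpha'=\alpha\},\qquad W_j(u,u'):=\{x\in G:d(u,xu')=j\}.\]
The element $(s,t)$ maps these sets onto $W(s\alpha,t\alpha')$ and $W_j(su,tu')$ respectively. Define ideals
\[\Fin=\cI_{-2}\subset\cI_{-1}\subset\cI_0\subset\cI_1\subset\cdots\]
as follows. The ideal $\cI_{-1}$ is generated by the sets $W(\alpha,\alpha')$. For $j\geq0$, the ideal $\cI_j$ is generated by $\cI_{j-1}$ and the sets $W_j(u,u')$.

\begin{lem}\label{strata}
The set $W(\alpha,\alpha')$ is roaming off $\Stab(\alpha)\times\Stab(\alpha')$ modulo $\Fin$. For $j\geq0$, the set $W_j(u,u')$ is roaming off $\Stab(u)\times\Stab(u')$ modulo $\cI_{j-1}$.
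\end{lem}
\begin{proof}
Invariance is clear. Assume that $(s\alpha,t\alpha')\neq(\alpha,\alpha')$, and take $x$ in $W(\alpha,\alpha')\cap W(s\alpha,t\alpha')$. Then $\alpha'\neq t\alpha'$, and the images of these two edges under $x$ are prescribed. By \eqref{acyl} there is at most one such $x$.

Now assume that $(su,tu')\neq(u,u')$, and take $x\in W_j(u,u')\cap W_j(su,tu')$.

If $j=0$, then $x$ maps the segment $[u',tu']$ onto $[u,su]$, and these segments are non-trivial. So $x\in W(\alpha,\alpha')$, where $\alpha'$ and $\alpha$ are their first edges.

If $j\geq1$, consider the concatenation of $[su,u]$, $[u,xu']$ and $[xu',xtu']$. Its length is greater than $j$ and its endpoints are at distance $j$, so it backtracks at $u$ or at $xu'$. In the first case $x\in W_{j-1}(u_1,u')$, where $u_1$ is the neighbour of $u$ in the direction of $su$. In the second case $x\in W_{j-1}(u,u_1')$, where $u_1'$ is the neighbour of $u'$ in the direction of $tu'$. The vertices $u_1,u_1'$ do not depend on $x$, so the intersection belongs to $\cI_{j-1}$.
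\end{proof}

\begin{prop}
The group $G$ has (AO).
\end{prop}
\begin{proof}
{\sc Step 1.} For every $j\geq-1$, the space $\cH(\cI_j)\ominus\cH(\cI_{j-1})$ is tempered.

By Lemmas \ref{roaming} and \ref{strata}, it suffices to check that each of the non-empty sets in Lemma \ref{strata} is tempered at infinity under the corresponding subgroup.

On $W_0(u,u')$ the action is isomorphic to $F\times F\acts F$, and on $W(\alpha,\alpha')$ it is isomorphic to its restriction $C\times C\acts C$. Both are covered by Example \ref{exfree}.

For $W_1(u,u')$ we may assume, after a translation, that $u$ and $u'$ are adjacent. Then $W_1(u,u')=\Stab(u)\Stab(u')$, and the stabilizer of the identity is the diagonal copy of the edge group. So the action is the one in Lemma \ref{edge}.

For $j\geq2$ the action on $W_j(u,u')$ is free. Indeed, if $sxt^{-1}=x$ with $s\in\Stab(u)$ and $t\in\Stab(u')$, then $s=xtx^{-1}$ fixes $[u,xu']$, and $s=t=e$ by \eqref{acyl}. A free action gives a multiple of the regular representation.

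{\sc Step 2.} Put $\cI_\infty:=\bigcup_j\cI_j$. Then $\cH\ominus\cH(\cI_\infty)$ is tempered.

By \eqref{acyl}, $G$ acts freely on the set of oriented segments of length $2$ in $T$. So there is an equivariant map $\kappa$ from this set to $G$. Fix a vertex $u$. When $d(u,xu)\geq2$, let $\mu(x)$ be the image under $\kappa$ of the uniform measure on the subsegments of length $2$ of $[u,xu]$, oriented away from $u$. Choose $\mu(x)$ arbitrarily otherwise.

For fixed $s,t\in G$, the endpoints of $[u,sxt^{-1}u]$ are at bounded distance from those of $s[u,xu]$. So these segments share all but a bounded number of their subsegments of length $2$. Hence $\|\mu(sxt^{-1})-s\mu(x)\|_1\to0$ as $d(u,xu)\to\infty$. Every set on which $d(u,xu)$ is bounded belongs to $\cI_\infty$, so Example \ref{exfree} and Lemma \ref{marker} apply.

The space $\cH\ominus\cH(\Fin)$ is the orthogonal sum of the spaces considered in the two steps. It is therefore tempered.
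\end{proof}

\subsection{Failure of bi-exactness}

The following counting argument is close to the proof that graphs of large girth do not have property A \cite{Wi11}.

\begin{proof}[Proof of Theorem B(2)]
Assume that $\mu:G\to\Prob(G)$ satisfies \eqref{S}. For $v\in F/C$, let $\zeta_v\in\Prob(F)$ be the image of $\mu(x_v)$ under the retraction $G\to F$ which sends $\bar f$ to $f$. Let $S$ be the free generating set of $F$. By \eqref{embed}, for all but finitely many $v$ we have
\begin{equation}\label{almost}
\|\zeta_{sv}-s\zeta_v\|_1\leq1/4\quad\text{for all }s\in S^{\pm1}.
\end{equation}
By assumption there is a finite subgraph $\Theta$ of the Schreier graph with $|E(\Theta)|\geq\frac32|V(\Theta)|$, all of whose vertices satisfy \eqref{almost}.

For $s\in S^{\pm1}$, let $F[s]$ be the set of reduced words whose leftmost letter is $s$. Give the half-edge $(v,s)$ the weight $\zeta_v(F[s^{-1}])$. The weights at any vertex add up to at most $1$. An edge from $v$ to $sv$ consists of the half-edges $(v,s)$ and $(sv,s^{-1})$. Since $s^{-1}F[s]=F\setminus F[s^{-1}]$, its total weight is
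\[\zeta_v(F[s^{-1}])+\zeta_{sv}(F[s])\geq\zeta_v(F[s^{-1}])+\zeta_v(s^{-1}F[s])-\tfrac14=\tfrac34.\]
Summing over the edges gives $\frac34|E(\Theta)|\leq|V(\Theta)|$, a contradiction.
\end{proof}

\section{A malnormal subgroup: proof of Theorem A}

We now look for a subgroup $C$ to which both parts of Theorem B apply. Put $q:=10^7$ and $S_0:=\{a_i,b_i:1\leq i\leq q\}$. Let $F$ be the free group on $S:=S_0\sqcup\{y,z\}$. An $S_0$-graph is in particular an $S$-graph.

\subsection{The finite graphs}

\begin{prop}\label{graphs}
There exist finite connected $S_0$-graphs $\Theta_n$ and integers $\ell_n\geq1$, for $n\geq1$, with the following properties.
\begin{enumerate}[(a)]
\item The degrees in $\Theta_n$ are at most $4$, and $|E(\Theta_n)|\geq\frac32|V(\Theta_n)|$.
\item Every non-trivial closed reduced path in $\Theta_n$ has length greater than $\ell_n$. The label of a reduced path of length $\ell_n$ in $\Theta_n$ is not the label of any other path in $\Theta_1\sqcup\dots\sqcup\Theta_n$.
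\item For all $k\leq n$ and $f\in\ell^2(\Sigma_k)$ we have $\|\pi_{\Theta_n}(f)\|\leq8(k+1)\|f\|_2$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume that $\Theta_1,\dots,\Theta_{n-1}$ have been constructed, with $N'$ vertices in total. By compactness, for each $k\leq n$ there is a finite set of non-negative functions on $\Sigma_k$, of $\ell^2$-norm at most $2$, such that the modulus of any unit vector of $\ell^2(\Sigma_k)$ is dominated by one of them. Let $\cF$ be the union of these finite sets. Choose $J\geq1$ such that $2^{1-J}|\cF|\leq1/100$, and let $\ell\geq Jn$ be a large integer.

We start from Margulis' graphs \cite{Ma82}. Choose a prime $p$ with $3^\ell+1<p\leq3^{\ell+1}$. The matrices $a=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free subgroup of $\SL_2(\Z)$, and a word of length at most $\ell$ in them has entries bounded by $3^\ell$. So the Cayley graph of $\SL_2(\Z/p)$ with respect to $a,b$ has girth greater than $\ell$. It has $N\leq27^{\ell+1}$ vertices and $2N$ edges.

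Give the edges independent uniform colours in $\{1,\dots,q\}$. Relabel an $a$-edge of colour $i$ by $a_i$, and a $b$-edge of colour $i$ by $b_i$. This gives a random $S_0$-graph $Y$. A word $w\in F$ of length $l\leq\ell$ can label a path in $Y$ only if it is a word in $S_0^{\pm1}$ which stays reduced when the indices are erased. For $l\geq1$ there are $4\cdot3^{l-1}q^l$ such words. Each of them labels a path from a given vertex $v$ with probability $q^{-l}$, because the underlying path has $l$ distinct edges. Denoting this probability by $P_v(w)$, we get
\begin{equation}\label{square}
\sum_{|w|\leq\ell}P_v(w)^2\leq1+\sum_{l\geq1}4\cdot3^{l-1}q^{-l}\leq4.
\end{equation}

{\sc Step 1.} With probability tending to $1$ as $\ell\to\infty$, the graph $Y$ satisfies (b) with $\ell_n=\ell$.

Consider two paths of length $\ell$ in the Cayley graph which have the same reduced label in $a,b$ and different origins. Their $i$-th edges $e_i$ and $e_i'$ are different for every $i$. The edges $e_i$ are pairwise distinct, and so are the edges $e_i'$. Hence the $\ell$ links $\{e_i,e_i'\}$ form disjoint paths and cycles of length at least $2$ on the set of edges. A path or cycle with $r$ links imposes at least $r/2$ independent equalities of colours. So the two paths receive the same label in $Y$ with probability at most $q^{-\ell/2}$.

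The earlier graphs contain at most $4\cdot3^{\ell-1}N'$ reduced paths of length $\ell$. Altogether, (b) fails with probability at most
\[4\cdot3^{\ell-1}\big(N^2q^{-\ell/2}+NN'q^{-\ell}\big).\]
This tends to $0$, since $3\cdot27^2<\sqrt q$.

{\sc Step 2.} Deleting the bad vertices.

Take $f\in\cF$, supported on $\Sigma_k$. Put $f'(g):=f(g)+f(g^{-1})$, $A:=\pi_Y(f')$ and $R:=4(k+1)$. The matrix $A$ is symmetric with non-negative entries, and $\|\lambda(f')\|\leq R$ by \eqref{haagerup}. The convolution power $f'^{*J}$ is symmetric, is supported on words of length at most $\ell$, and satisfies $\|f'^{*J}\|_2\leq R^J$. By \eqref{submult}, \eqref{square} and the Cauchy--Schwarz inequality, every vertex $v$ satisfies
\[\mathbb{E}\big[(A^J\mathbf 1)(v)\big]\leq\sum_wf'^{*J}(w)P_v(w)\leq2R^J.\]
Call $v$ \emph{bad} if $(A^J\mathbf 1)(v)>(2R)^J$ for some $f\in\cF$. By Markov's inequality, each vertex is bad with probability at most $2^{1-J}|\cF|\leq1/100$. So with probability at least $9/10$ there are at most $N/10$ bad vertices.

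Fix $\ell$ and a colouring for which this bound and (b) both hold. After deleting the bad vertices, at least $2N-4N/10>\frac32N$ edges remain. So some component $\Theta_n$ of the remaining graph satisfies (a), and it inherits (b).

{\sc Step 3.} The graph $\Theta_n$ satisfies (c).

With $f$, $A$ and $R$ as above, put $h:=\sum_{i=0}^{J-1}(2R)^{-i}A^i\mathbf 1$. Then $h\geq1$ and
\[Ah=2R\big(h-\mathbf 1+(2R)^{-J}A^J\mathbf 1\big).\]
Hence $Ah\leq2Rh$ at every vertex which is not bad. On $\Theta_n$, the symmetric matrix $\pi_{\Theta_n}(f')$ is dominated entrywise by $A$. The Schur test with the function $h$ gives
\[\|\pi_{\Theta_n}(f)\|\leq\|\pi_{\Theta_n}(f')\|\leq2R=8(k+1).\]
By the choice of $\cF$ and entrywise domination, the same bound holds for every unit vector of $\ell^2(\Sigma_k)$.
\end{proof}

\subsection{The Schreier graph}

Take a ray with vertices $0,1,2,\dots$, whose edges go from $i$ to $i+1$ and are labelled $y$. For each $n\geq1$, join the vertex $n^2$ to one vertex of $\Theta_n$ by an edge labelled $z$. This gives a connected $S$-graph $\Xi_0$. Attach a tree at each missing half-edge, so as to obtain an $S$-graph $\Xi$ in which every vertex has degree $2|S|$.

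Then $F$ acts transitively on the vertices of $\Xi$. We define $C$ to be the stabilizer of the vertex $0$, so that $\Xi$ is the Schreier graph of $F/C$. Note that collapsing each $\Theta_n$ to a point turns $\Xi$ into a tree. In particular, a reduced path which leaves $\Theta_n$ never comes back to it.

\begin{lem}\label{malnormal}
The subgroup $C$ is malnormal in $F$.
\end{lem}
\begin{proof}
We must show that if $g\neq e$ fixes two vertices $v$ and $v'$, then $v=v'$. After conjugating, we may assume that $g$ is cyclically reduced. The powers of $g$ then label two periodic bi-infinite reduced paths, through $v$ and $v'$. These paths stay in $\Xi_0$, and each of them uses an edge of some $\Theta_n$. Let $n$ be the largest index which occurs in either of them, say in the first.

A maximal non-trivial portion of the first path inside $\Theta_n$ is either the whole path, or a closed path based at the endpoint of the $z$-edge. By (b), it contains a subpath of length $\ell_n$. The corresponding subpath of the second path is labelled by letters of $S_0^{\pm1}$, so it lies in $\Theta_1\sqcup\dots\sqcup\Theta_n$. By (b) again, the two subpaths coincide. Hence $v=v'$.
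\end{proof}

\begin{lem}\label{tempered}
The action $F\acts F/C$ is tempered at infinity.
\end{lem}
\begin{proof}
Let $\pi$ be the representation on $\ell^2(F/C)$. Fix $k\geq0$, and let $D$ be the finite set of vertices at distance at most $k$ from $\bigcup_{n\leq k}\Theta_n$. We will show that
\begin{equation}\label{goal}
\Big(\sum_{g\in\Sigma_k}\langle\pi(g)\xi,\eta\rangle^2\Big)^{1/2}\leq9(k+1)^3
\end{equation}
for all non-negative unit vectors $\xi,\eta$ such that $\xi$ vanishes on $D$. By duality, this gives $\|\pi(f)(1-P_D)\|\leq9(k+1)^3\|f\|_2$ for $f\in\ell^2(\Sigma_k)$. Lemma \ref{RD} then applies to $\cH\ominus\cH(\Fin)$, which proves the lemma.

Put $\Theta:=\bigsqcup_{n>k}\Theta_n$. The components of $\Theta$ are at mutual distance greater than $2k$. So from any vertex of $\Xi$ there is at most one reduced path of length at most $k$ which meets $\Theta$ exactly at its endpoint. For $|h|\leq k$ and $w\in V(\Theta)$, put $\xi_h(w):=\xi(h^{-1}w)$ if the path labelled $h^{-1}$ from $w$ meets $\Theta$ only at $w$, and $\xi_h(w):=0$ otherwise. Define $\eta_h$ in the same way. Then
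\begin{equation}\label{pieces}
\sum_{|h|\leq k}\|\xi_h\|^2\leq1,\qquad\sum_{|h|\leq k}\|\eta_h\|^2\leq1.
\end{equation}

Let $\Phi$ be the forest obtained from $\Xi$ by deleting the vertices of all the graphs $\Theta_n$. A reduced path of length $k$ starting in the support of $\xi$ either lies in $\Phi$, or meets $\Theta$ in a single subpath. Therefore, for $g\in\Sigma_k$,
\[\langle\pi(g)\xi,\eta\rangle\leq\langle\pi_\Phi(g)\xi,\eta\rangle+\sum_{i+j+l=k}\langle\pi_\Theta(g_2)\xi_{g_1},\eta_{g_3^{-1}}\rangle,\]
where $g=g_3g_2g_1$ with $|g_1|=i$, $|g_2|=j$ and $|g_3|=l$.

As a function of $g$, the first term has $\ell^2$-norm at most $k+1$, because $\Phi$ is a forest. For fixed $(i,j,l)$,the dual form of (c) gives
\[\sum_{g_2\in\Sigma_j}\langle\pi_\Theta(g_2)\xi_{g_1},\eta_{g_3^{-1}}\rangle^2\leq64(k+1)^2\|\xi_{g_1}\|^2\|\eta_{g_3^{-1}}\|^2.\]
Summing over $g_1$ and $g_3$ and using \eqref{pieces}, we see that this term has $\ell^2$-norm at most $8(k+1)$. There are at most $(k+1)^2$ triples $(i,j,l)$, and \eqref{goal} follows.
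\end{proof}

\subsection{Proofs of Theorem A and Corollary C}

\begin{proof}[Proof of Theorem A]
Put $G:=F*_CF$. By Lemmas \ref{malnormal} and \ref{tempered} and Theorem B(1), $G$ has (AO). By property (a) and Theorem B(2), it is not bi-exact.

The group $G$ is finitely generated. It is torsion-free and exact, being an amalgamated free product of groups with these properties \cite{Dy04}. Finally, an element with a finite conjugacy class centralizes a finite index subgroup of $C$. It then belongs to $C$, which is malnormal in $G$. By (a), $C$ is a non-abelian free group, so this element is trivial.
\end{proof}

\begin{proof}[Proof of Corollary C]
The factor $LG$ is solid by \cite{Oz04}. It is not bi-exact, since $LG$ is bi-exact only if $G$ is \cite{DP23}. For an exact group, the existence of a unital completely positive lift of \eqref{AO} is equivalent to bi-exactness \cite[Lemma 15.1.4]{BO08}.
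\end{proof}

\section{Crossed products: proof of Theorem D}

We keep the notation of Theorem D and put
\[N:=B\rtimes C,\qquad M_1:=B\rtimes F,\qquad M_2:=B\rtimes\bar F,\]
so that $M=M_1*_NM_2$. For $A\subset pMp$, we write $\cN_{pMp}(A)$ for its normalizer. Recall from \cite{OP10} that $P\subset pMp$ is \emph{amenable relative to} $N$ if $p\langle M,e_N\rangle p$ carries a $P$-central state which restricts to the normalized trace on $pMp$. We use two known theorems.

\begin{thm}[\cite{Va14}, Theorem A]\label{vaes}
Let $A\subset pMp$ be amenable relative to $M_1$ or $M_2$, and put $P:=\cN_{pMp}(A)''$. Then $A\prec_MN$, or $P\prec_MM_i$ for some $i$, or $P$ is amenable relative to $N$.
\end{thm}

\begin{thm}[\cite{PV14b}, Theorem 1.4]\label{PV}
Let $L=B_0\rtimes F$ for a trace-preserving action on an amenable tracial von Neumann algebra $B_0$, and let $A\subset rLr$ be amenable. Then $A\prec_LB_0$, or $\cN_{rLr}(A)''$ is amenable.
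\end{thm}

The next lemma disposes of the third alternative in Theorem \ref{vaes}. For subgroups it amounts to the following remark, in the spirit of \cite{TD20}: the square of an atomless invariant mean on $G/C$ lives off the diagonal, where the action is free.

\begin{lem}\label{relative}
If $P\subset pMp$ is amenable relative to $N$ and $P\not\prec_MN$, then $P$ is amenable.
\end{lem}
\begin{proof}
Put $K:=L^2(\langle M,e_N\rangle,\Tr)=L^2(M)\otimes_NL^2(M)$. Define $\cT:L^1(\langle M,e_N\rangle)\to L^1(M)$ by $\tau(\cT(X)x)=\Tr(Xx)$. By \cite[Proposition 2.4]{PV14a}, there is a net of positive vectors $\xi_i\in pKp$ such that
\[\cT(\xi_i^2)\leq p,\qquad\|\cT(\xi_i^2)-p\|_1\to0,\qquad\|a\xi_i-\xi_ia\|_2\to0\quad(a\in P).\]
In particular each $\xi_i$ is left and right $M$-bounded, with bound $1$. Put $\zeta_{ij}:=\xi_i\otimes_M\xi_j\in K\otimes_MK$. For $a\in P$ and $x\in pMp$ we have
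\[\|a\zeta_{ij}-\zeta_{ij}a\|\leq\|a\xi_i-\xi_ia\|_2+\|a\xi_j-\xi_ja\|_2,\qquad\lim_i\lim_j\langle x\zeta_{ij},\zeta_{ij}\rangle=\tau(x).\]

Write $K\otimes_MK=L^2(M)\otimes_NL^2(M)\otimes_NL^2(M)$, and split the middle factor as $L^2(N)\oplus(L^2(M)\ominus L^2(N))$. This gives a decomposition of $M$-bimodules $K\otimes_MK=K\oplus K'$. The projection onto $K$ maps $\xi\otimes_M\xi_j$ to $\xi\xi_j$, for $\xi$ in the span of $Me_NM$. It follows that $\|\xi_j\|_\infty\leq1$, and that the component of $\zeta_{ij}$ in $K$ has square norm $\Tr(\xi_i^2\xi_j^2)$.

The net $(\xi_j^2)_j$ is bounded in $pKp$ and asymptotically commutes with $P$. Since $P\not\prec_MN$, the only $P$-central vector in $pKp$ is $0$. So $\xi_j^2\to0$ weakly, and $\lim_j\Tr(\xi_i^2\xi_j^2)=0$ for every $i$. Thus the vectors $\zeta_{ij}$ lie asymptotically in $K'$.

For $g\notin C$ and $x\in N$, malnormality gives $E_N(u_g^*xu_g)=u_g^*E_B(x)u_g$. So each double coset $CgC\neq C$ contributes one copy of $L^2(M)\otimes_BL^2(M)$ to $K'$. The iterated limit of the vector states defined by the $K'$-components of the $\zeta_{ij}$, once normalized, shows that $P$ is amenable relative to $B$. As $B$ is amenable, so is $P$.
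\end{proof}

\begin{proof}[Proof of Theorem D]
Put $P:=\cN_{pMp}(A)''$, and assume by contradiction that $A\not\prec_MB$ and that $P$ is not amenable. Cutting by a central projection of $P$, we may assume that $P$ has no amenable direct summand.

We use intertwining in the following form \cite{Po06}. Let $A\subset Q\subset pMp$ and $L\in\{N,M_1,M_2\}$, and suppose that $Q\prec_ML$. Then there are an integer $n$, a projection $r\in L^n:=M_n(\C)\otimes L$, a normal unital $*$-homomorphism $\theta:Q\to rL^nr$ and a non-zero partial isometry $v\in p(M_{1,n}(\C)\otimes M)r$ such that $xv=v\theta(x)$ for all $x\in Q$. We may assume that $r$ is the support of $E_{L^n}(v^*v)$. In that case
\begin{equation}\label{notB}
\theta(A)\not\prec_{L^n}B^n.
\end{equation}
Indeed, left multiplication by $v$ is injective on $r(\C^n\otimes L^2(L))$. It would turn a non-zero $\theta(A)$-$B$-subbimodule of finite dimension over $B$ into such an $A$-$B$-subbimodule of $pL^2(M)$.

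{\sc Step 1.} If $A\prec_MN$, then $P\prec_MN$.

This is Popa's mixing argument \cite{Po06}. Take $\theta$ and $v$ for $Q=A$ and $L=N$, and write $E:=E_{N^n}$. By \eqref{notB}, there are unitaries $w_k\in A$ such that $\|E_{B^n}(x\theta(w_k)x')\|_2\to0$ for all $x,x'\in N^n$. For $g,h\notin C$, the set $gCh\cap C$ has at most one element. Hence $\|E(x^*\theta(w_k)x)\|_2\to0$ for every $x\in(M_n(\C)\otimes M)\ominus N^n$.

Given $u\in\cN_{pMp}(A)$, put $x:=v^*uv-E(v^*uv)$. Then $\theta(w_k)x=x\theta(u^*w_ku)$, so
\[\|E(x^*x)\|_2=\|E(x^*\theta(w_k)x)\|_2\to0.\]
Thus $x=0$, and $v^*Pv\subset N^n$. Since $vv^*\in A'\cap pMp\subset P$, we get $P\prec_MN$.

{\sc Step 2.} Conclusion.

By Theorem \ref{vaes}, Step 1 and Lemma \ref{relative}, we have $P\prec_MM_i$ for some $i$. Take $\theta$ for $Q=P$ and $L=M_i$. The algebra $L^n$ is a crossed product of $B^n$ by a free group. By \eqref{notB} and Theorem \ref{PV}, the normalizer of $\theta(A)$ generates an amenable algebra. This algebra contains $\theta(P)$, which is isomorphic to a non-zero direct summand of $P$. This is a contradiction.
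\end{proof}

\end{document}
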